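\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathfrak p}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}

\title{A hyperbolic group with unavoidable zero curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a hyperbolic group which acts convex cocompactly on a Hadamard manifold, but on no negatively curved Hadamard manifold of any dimension. This gives a negative answer to the Riemannian version of the question whether hyperbolic CAT(0) groups are CAT($-1$).
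\end{abstract}

\section{Introduction}

\subsection{Main result}

Let a group act properly and cocompactly on a proper CAT(0) space. By the flat plane theorem of Eberlein and Gromov, the group is hyperbolic unless the space contains a Euclidean plane, see \cite{BH}, Theorem III.H.1.5. So flat planes are the only obstruction to negative curvature on the large scale. It is a long-standing question whether they are also the only obstruction on the small scale, that is, whether a hyperbolic CAT(0) group acts properly and cocompactly on some CAT($-1$) space, compare \cite{Gr} and \cite{BC}. In this paper we settle the question in the category of Riemannian manifolds.

We call an isometric action on a Hadamard manifold \emph{convex cocompact} if it is proper and preserves a non-empty closed convex subset with compact quotient. Proper cocompact actions are a special case.

\begin{theorem}\label{thm:main}
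There is a torsion-free hyperbolic group $G$ with the following properties.
\begin{enumerate}
\item $G$ acts convex cocompactly on a Hadamard manifold.
\item Let $\Gamma$ be any group containing a finite index subgroup of $G$. If $\Gamma$ acts convex cocompactly on a Hadamard manifold $X$, then $X$ contains a non-degenerate, totally geodesic flat triangle. In particular, $X$ is not negatively curved.
\end{enumerate}
\end{theorem}

No assumption is made on the dimension of $X$. Together with the hyperbolization theorem of Pedro Ontaneda \cite{O}, our construction yields cocompact examples.

\begin{corollary}\label{cor:closed}
There is a closed Riemannian manifold $M$ of non-positive sectional curvature such that $\pi_1(M)$ is hyperbolic and no finite index subgroup of $\pi_1(M)$ embeds in the fundamental group of a closed negatively curved manifold of any dimension.
\end{corollary}

The closest earlier result known to us is due to Noel Brady and John Crisp \cite{BC}. They found a hyperbolic group which acts geometrically on a two-dimensional CAT(0) complex, while a CAT($-1$) model requires dimension three. In their example the obstruction disappears once there is more room. There are also obstructions which do not depend on the dimension. Garland's method \cite{Ga}, \cite{Z} leads to groups which fix a point in every Hadamard manifold, \cite{W}, \cite{IN}, and a hyperbolic group without any geometric CAT(0) action has recently been announced in \cite{OA}. However, these results exclude non-positive curvature together with negative curvature. In order to separate the two conditions we need a comparison inequality which is \emph{exactly} an equality, and we need it in the absence of flat planes.

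We obtain $G$ as the fundamental group of a finite triangle complex $K$ lying precisely on the borderline of Garland's method. The links of $K$ have large girth, which makes $G$ hyperbolic. Their spectral gap forces every equivariant harmonic map into a Hadamard manifold to have flat triangles. The links are found by a random construction. Random errors would normally destroy the borderline inequality, so we assemble the links from pieces each of which has the extremal functions as exact eigenfunctions.

It remains to thicken $K$ to a non-positively curved manifold with convex boundary. For this we map the universal covering of $K$ to a symmetric space of rank two and pull back a large neighborhood. Its boundary is not convex. But in rank two the concave directions are compensated by the negative curvature of the ambient space, and a conformal change makes the boundary convex. This step is a smooth relative of the criterion of Alexander, Berg and Bishop \cite{ABB}, and of the fact that subsets without holes inherit upper curvature bounds in dimension two \cite{LS}.

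Let us point out the limits of the result.
\begin{itemize}
\item The group $G$ acts geometrically on a singular CAT($-1$) space. Thus we do not answer the question for general CAT(0) spaces.
\item Some compactness assumption is needed in part 2 of Theorem \ref{thm:main}. A group acting properly on a Hadamard manifold $X$ also acts properly on the negatively curved warped product $\R\times_{e^t}X$.
\item The manifolds which we construct have very large dimension. We have not tried to estimate it.
\end{itemize}

\subsection{Structure of the paper}

Section 2 collects the Riemannian tools. Section 3 is combinatorial and provides the links. In Section 4 we define the complex $K$ and prove that its fundamental group forces flat triangles. In Section 5 we thicken $K$ and complete the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:closed}.

\section{Riemannian geometry}

\subsection{Basics and notation}

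Our reference for non-positive curvature is \cite{BH}. Manifolds and metrics are smooth, and $\sec(\Pi)$ denotes the sectional curvature of a tangent plane $\Pi$. Given $\Pi$, we write $\nu^\top$ and $\nu^\perp$ for the components of a vector $\nu$ tangent and normal to $\Pi$, and $\tr_\Pi$ for the trace of a symmetric form restricted to $\Pi$.

In a Hadamard manifold the inverse $\log_p$ of the exponential map is $1$-Lipschitz:
\begin{equation}\label{eq:log}
d(q,r)\geq|\log_pq-\log_pr|.
\end{equation}
If $\log_pq$ and $\log_pr$ are linearly dependent, then $p,q,r$ lie on a geodesic. If they are independent and equality holds in \eqref{eq:log}, then $p,q,r$ span a totally geodesic flat triangle, \cite{BH}, Proposition II.2.9.

The curvature of a conformally changed metric $\bar g=e^{2u}g$ is given by the classical formula
\begin{equation}\label{eq:conf}
e^{2u}\,\overline{\sec}(\Pi)=\sec(\Pi)-\tr_\Pi\Hess u-|(\nabla u)^\perp|^2.
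\end{equation}
The second fundamental form $\mathrm{II}$ of a boundary with outer unit normal $\nu$ changes to $e^u(\mathrm{II}+\partial_\nu u\cdot g)$. Here the sign is chosen so that $\mathrm{II}>0$ means strict convexity.

\subsection{Symmetric spaces of rank two}

Let $Y$ be a symmetric space of non-compact type with base point $o$. We identify $T_oY$ with the summand $\p$ in the Cartan decomposition. For a unit vector $\nu$ let $J_\nu=-R(\cdot,\nu)\nu$. This is a non-negative symmetric operator. At $o$, its kernel is the centralizer of $\nu$ in $\p$.

\begin{lemma}\label{lem:rank}
Assume that $Y$ has rank two. For every $\delta>0$ there is $\eta>0$ with the following property. Let $f$ be the distance function to a complete, connected, totally geodesic submanifold of $Y$. Let $\Pi$ be a tangent plane at a point where $f\geq1$. If $|(\nabla f)^\perp|\geq\delta$, then
\[\sec(\Pi)\leq-\eta\qquad\text{or}\qquad\tr_\Pi\Hess f\geq\eta.\]
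\end{lemma}

\begin{proof}
Set $\nu=\nabla f$ and let $r\geq1$ be the value of $f$. For $v\perp\nu$ the second variation formula gives
\[\Hess f(v,v)=\int_0^r|V'|^2+\langle J_\nu V,V\rangle\]
for a suitable field $V$ along the shortest geodesic, with $V(r)=v$. We use a parallel frame, in which $J_\nu$ is constant. Minimizing over all fields with $V(r)=v$, we get $\Hess f\geq\sqrt{J_\nu}\tanh(r\sqrt{J_\nu})\geq cJ_\nu$, where $c>0$ depends only on $Y$.

The function $|\sec(\Pi)|+\tr_\Pi J_\nu$ vanishes at a pair $(\Pi,\nu)$ based at $o$ only if $\Pi+\R\nu$ is an abelian subspace of $\p$. In rank two this means $\nu\in\Pi$. By compactness and homogeneity, the function has a positive lower bound on the pairs with $|\nu^\perp|\geq\delta$. The lemma follows.
\end{proof}

We will use the symmetric space of $\mathrm{SO}(2,n)$, $n\geq3$. It has rank two. Here $\p=\R^2\otimes\R^n$ is the space of real $(n\times2)$-matrices with its standard scalar product. Two matrices $\xi,\zeta\in\p$ commute if and only if $\xi^t\zeta$ and $\xi\zeta^t$ are symmetric. We identify $\R^2$ with $\C$ and $\p$ with $\C^n$. Then, for orthogonal vectors $x,y\in\R^n$ and $c\in\C$, the elements $cx$ and $icy$ commute.

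\subsection{Collars}

Extensions of negatively curved metrics across a convex boundary are well known, see \cite{PV}. We need control of the metric at infinity and include the proof.

\begin{lemma}\label{lem:collar}
Let $W$ be a compact Riemannian manifold with $\sec\leq0$. Assume that $\partial W$ is strictly convex and that $\sec<0$ along $\partial W$. Then $W\cup([0,\infty)\times\partial W)$ carries a complete metric with $\sec\leq0$ such that $\partial W$ is strictly convex, $\sec<0$ outside $W$, and the metric on $[0,\infty)\times\partial W$ has the form $dr^2+e^{2r}h$.
\end{lemma}

\begin{proof}
Write the metric near $\partial W$ as $dr^2+g_r$, $r\in[-2\rho,0]$. We take $\rho$ so small that $\sec<0$ there and all levels of $r$ are strictly convex. Choose a smooth family of metrics $k_r$ with $k_r=g_r$ for $r\leq-\rho$, which is constant for $r\geq0$. Let $S$ be the shape operator of the levels in $dr^2+k_r$, and let $Q(v,w)=\langle R(v,w)w,v\rangle$ for this metric.

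Choose a smooth convex function $\chi(r)\geq0$, vanishing near $-2\rho$, with $\chi'=a$ for $r\geq-\rho$. Consider $dr^2+e^{2\chi}k_r$. Any tangent plane has an orthonormal basis $e^{-\chi}v$, $\cos\alpha\,\partial_r+e^{-\chi}\sin\alpha\,w$, where $v,w$ are $k_r$-orthonormal. By the equations of Riccati, Gauss and Codazzi, its curvature is
\begin{align*}
Q(v,\cos\alpha\,\partial_r+e^{-\chi}\sin\alpha\,w)
&-\cos^2\alpha\,\big(\chi''+\chi'^2+2\chi'\langle Sv,v\rangle\big)\\
&-\sin^2\alpha\,\big(\det(\chi'+S)-e^{-2\chi}\det S\big),
\end{align*}
where the determinants are taken on the span of $v$ and $w$. For $r\leq-\rho$ the first term is negative and both brackets are non-negative. For $r\geq-\rho$ the expression is at most $C(1+a)-a^2$, with $C$ independent of $a$. So for large $a$ the curvature is negative and all levels are strictly convex. Multiplying the whole metric by $a^2$ finishes the proof.
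\end{proof}

The next result is established in Section 11 of \cite{O}, as the main step in the proof of Theorem A there; see also \cite{Be}. It will be used only for Corollary \ref{cor:closed}.

\begin{theorem}\label{thm:ontaneda}
Let $(B,h)$ be a closed connected Riemannian manifold which bounds a compact smooth manifold. Assume that the Whitehead group of $\pi_1(B)$ vanishes. Then, for arbitrarily large $t$, there is a compact negatively curved manifold whose boundary has a collar isometric to $([t,t+\epsilon)\times B,\,dr^2+e^{2r}h)$, for some $\epsilon>0$.
\end{theorem}

\section{Triple systems}

\subsection{Generalities}

A \emph{triple system} consists of three finite sets $P_j\subset\R^n$ of unit vectors, indexed by $j\in\Z/3$, and a non-empty set $T\subset P_0\times P_1\times P_2$ such that
\[\tau_0+\tau_1+\tau_2=0\qquad\text{for all }\tau\in T.\]
The elements of the disjoint union $P=P_0\sqcup P_1\sqcup P_2$ are called \emph{points}. We view each triple as a subset of $P$. The \emph{incidence graph} $L$ has the vertex set $P\sqcup T$, and an edge from $p$ to $\tau$ whenever $p\in\tau$.

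For a function $f$ on $P$ let $\bar f(\tau)$ be the mean of its three values on $\tau$. A \emph{weight} $m:T\to[0,\infty)$ defines two quadratic forms,
\[
\mathcal D_m(f)=\sum_{\tau}m(\tau)\sum_{p\in\tau}|f(p)-\bar f(\tau)|^2,\qquad
\mathcal M_m(f)=\sum_{\tau}m(\tau)\sum_{p\in\tau}|f(p)|^2.
\]
Note that $0\leq\mathcal D_m\leq\mathcal M_m$.

\begin{definition}
A triple system is \emph{critical} if there is a positive weight $m$ such that all functions $f:P\to\R$ satisfy
\begin{equation}\label{eq:crit}
\mathcal D_m(f)\geq\tfrac12\min_{c}\mathcal M_m(f-c).
\end{equation}
\end{definition}

Summing over coordinates, \eqref{eq:crit} extends to functions with values in any Euclidean space. The aim of this section is the following existence result.

\begin{proposition}\label{prop:system}
There is a critical triple system whose incidence graph has girth at least $10$ and in which every point lies in at least three triples.
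\end{proposition}

We say that a weight $m$ is \emph{balanced} if for all $j$ and all $p\in P_j$
\[\sum_{\tau:\,\tau_j=p}m(\tau)\,(\tau_{j+1}-\tau_{j+2})=0.\]
Equivalently, the weighted means of $\tau_{j+1}$ and of $\tau_{j+2}$ over the triples through $p$ both equal $-p/2$. Sums of balanced weights are balanced. Let $E$ be the linear span of the functions given on $P_j$ by $f(p)=\alpha_j\langle p,\xi\rangle$, where $\xi\in\R^n$ and $\alpha_0+\alpha_1+\alpha_2=0$.

\begin{lemma}\label{lem:kernel}
If $m$ is balanced, then $E$ lies in the kernel of the symmetric bilinear form $\mathcal D_m-\frac12\mathcal M_m$.
\end{lemma}

\begin{proof}
The value of the form on $(f,g)$ is $\sum_pg(p)\sum_{\tau\ni p}m(\tau)\big(\frac12f(p)-\bar f(\tau)\big)$. For $f$ as above and $p\in P_j$, the weighted mean of $\bar f$ over the triples through $p$ is
\[\tfrac13\big(\alpha_j-\tfrac12\alpha_{j+1}-\tfrac12\alpha_{j+2}\big)\langle p,\xi\rangle=\tfrac12f(p).\qedhere\]
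\end{proof}

\subsection{Partitions}

Fix $s\geq2$ and set $n=3s$, $N=\binom{3s}{s}$. In the rest of this section a \emph{set} will mean an $s$-element subset $A$ of $\{1,\dots,3s\}$. We identify it with the unit vector in $\R^n$ in the direction of $1_A-\frac13$. Let each $P_j$ consist of all $N$ sets, and let $T_s$ consist of all ordered partitions of $\{1,\dots,3s\}$ into three sets. This is a triple system with $N\binom{2s}{s}$ triples, on which the symmetric group acts transitively.

Let $m_*$ be the constant weight on $T_s$ with total mass $1$. Then $\mathcal M_{m_*}(f)=\|f\|^2/N$, where $\|f\|^2=\sum_pf(p)^2$.

\begin{lemma}\label{lem:kneser}
If $f$ is orthogonal to $E$ and to the constants, then
\[\mathcal D_{m_*}(f)-\tfrac12\mathcal M_{m_*}(f)\geq\frac{\|f\|^2}{12sN}.\]
\end{lemma}

\begin{proof}
The Kneser graph, in which two sets are adjacent if they are disjoint, has the normalized eigenvalues
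\[\mu_i=(-1)^i\binom{2s-i}{s-i}\Big/\binom{2s}{s},\qquad0\leq i\leq s,\]
see \cite{GR}, Section 9.4. The eigenspace of $\mu_0=1$ consists of the constants, and that of $\mu_1=-\frac12$ consists of the functions $\langle\cdot,\xi\rangle$. For $i\geq2$ we have $|\mu_i|\leq\mu_2=\frac14-\frac1{4(2s-1)}$.

The eigenvalues of $\mathcal M_{m_*}-\mathcal D_{m_*}$ with respect to $\mathcal M_{m_*}$ are $\frac13(1+2\mu_i)$ on functions which do not depend on $j$, and $\frac13(1-\mu_i)$ on functions whose sum over $j$ vanishes. Hence the eigenvalue $1$ belongs to the constants, the eigenvalue $\frac12$ belongs to $E$, and all others are at most $\frac12-\frac1{6(2s-1)}$.
\end{proof}

\subsection{Removing short cycles}

Consider an indexed family, each member of which is a collection of sets; for instance, a family of triples. A \emph{short cycle} consists of $r\in\{2,3,4\}$ members $B_1,\dots,B_r$ with distinct indices and of $r$ distinct sets $A_i\in B_i\cap B_{i+1}$, $i\in\Z/r$. The position of a set within a triple is ignored here. We call a weight on $T_s$ \emph{sparse} if its support contains no short cycle. In this case the incidence graph of the support has girth at least $10$.

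First we find one sparse balanced weight, without any control of the spectrum. The proof combines the usual $\epsilon$-net argument \cite{HW} with Erd\H os' deletion method.

\begin{lemma}\label{lem:block}
For large $s$ there is a non-zero, sparse and balanced weight on $T_s$.
\end{lemma}

\begin{proof}
The balancing conditions can be written as $\sum m(\tau)a(\tau)=0$ with vectors $a(\tau)\in\R^d$, $d=9sN$. The sum of $a$ over the six orderings of a partition is zero. Hence, for every linear form $\xi$ on $\R^d$, the family $H_\xi=\{\tau:\xi(a(\tau))\leq0\}$ contains at least one sixth of $T_s$. By the Sauer--Shelah lemma, the number of distinct families $H_\xi$ is at most $(|T_s|+1)^d=\exp(O(s^2N))$.

Pick $k=s^3N$ independent, uniformly distributed triples. By Hoeffding's inequality, a given $H_\xi$ contains at most $k/12$ of them with probability at most $e^{-k/72}$. So, with probability tending to $1$, every $H_\xi$ contains more than $k/12$ of them.

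A random triple contains a given set with probability $3/N$, and two given distinct sets with probability at most $6/|T_s|$. Therefore the expected number of short cycles is at most
\[\sum_{r=2}^4k^r\Big(\frac9N\Big)^{r-2}\frac{54}{|T_s|}=O\big(k\,s^9\,2^{-s}\big).\]
Thus, for large $s$, there is an outcome in which we can destroy all short cycles by deleting at most $k/12$ triples, and in which the remaining triples still meet every $H_\xi$. Their vectors $a(\tau)$ are not contained in any open half-space bounded by a linear hyperplane. Hence $0$ is a convex combination of them.
\end{proof}

Now we superimpose many random copies of this weight. We will use the matrix Bernstein inequality, \cite{T}, Theorem 1.4, in the following form. If $Z_i$ are independent random symmetric $(d\times d)$-matrices with $0\leq Z_i\leq1$ and $\sum\mathbb EZ_i\leq v$, then
\begin{equation}\label{eq:bernstein}
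\mathbb P\Big(\big\|\textstyle\sum(Z_i-\mathbb EZ_i)\big\|\geq u\Big)\leq2d\,\exp\Big(-\dfrac{u^2}{2v+2u/3}\Big).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:system}]
Fix a weight on some $T_{s_0}$ as in Lemma \ref{lem:block}, with total mass $1$. Let $t$ be large and $s=ts_0$. Replacing each element of $\{1,\dots,3s_0\}$ by $t$ elements, we obtain a sparse balanced weight $m_0$ on $T_s$. Let $B_0$ be the collection of sets occurring in its support. The size of $B_0$ does not depend on $t$, and neither will the constants $C$ below.

Pick $s^6N$ independent, uniformly distributed permutations $\pi_i$ of $\{1,\dots,3s\}$. Set $m_i=\pi_im_0$ and call $B_i=\pi_iB_0$ a \emph{block}. A block is \emph{bad} if it belongs to a short cycle of blocks. Put $J=3s_0+1$.

We claim that, with probability tending to $1$ as $t\to\infty$, no set lies in $4J$ bad blocks. A block contains a given set with probability at most $C/N$. It contains two given distinct sets with probability at most $C2^{-t}/N$. Indeed, for distinct $A,A'\in B_0$ we have $t\leq|A'\setminus A|\leq s$. So, given $\pi_iA$, the set $\pi_iA'$ is uniformly distributed among at least $\binom{2s}{t}\geq2^t$ possibilities.

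Assume that a set $A$ lies in $4J$ bad blocks. We build a list of blocks in $J$ rounds. In each round we append a bad block through $A$ which is not yet listed, and then, in cyclic order, the unlisted members of a short cycle containing it. Every listed block meets the union of $\{A\}$ and its predecessors. The last block of each round meets this union in at least two sets. The list has at most $4J$ members. By the estimates above, the expected number of such lists, summed over all $A$, is at most
\[N\cdot(Cs^6)^{4J}\cdot2^{-tJ}\leq(Cs^6)^{4J}\,2^{-t},\]
since $N\leq2^{3s_0t}$. This proves the claim.

The forms $\mathcal D_{m_i}$ and $\mathcal M_{m_i}$ lie between $0$ and $\|\cdot\|^2$. Their expectations are $\mathcal D_{m_*}$ and $\mathcal M_{m_*}$. We apply \eqref{eq:bernstein} to both, with $d=3N$, $v=s^6$ and $u=s^4$. The right hand side tends to $0$. Hence, for large $t$, we can fix an outcome for which the claim holds and both sums are within $s^4$ of their expectations.

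Let $m$ be the sum of those $m_i$ whose blocks are not bad. This weight is balanced. It is sparse, since a short cycle of triples would either lie in the support of a single $m_i$ or produce a short cycle of the remaining blocks. For the same reason the supports of the remaining $m_i$ are disjoint, so $m\leq1$. By the claim, the omitted summands contribute at most $4J\|\cdot\|^2$ to either form. Therefore, for large $t$,
\begin{equation}\label{eq:close}
\|\mathcal D_m-s^6N\mathcal D_{m_*}\|\leq2s^4,\qquad\|\mathcal M_m-s^6N\mathcal M_{m_*}\|\leq2s^4.
\end{equation}
Let $F$ be the orthogonal complement of $E$ and the constants. By \eqref{eq:close} and Lemma \ref{lem:kneser}, the form $\mathcal D_m-\frac12\mathcal M_m$ is at least $(s^5/12-3s^4)\|\cdot\|^2\geq0$ on $F$. By Lemma \ref{lem:kernel}, it is non-negative on $E\oplus F$. Any function $f$ differs from an element of $E\oplus F$ by a constant $c$. Hence
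\[\mathcal D_m(f)=\mathcal D_m(f-c)\geq\tfrac12\mathcal M_m(f-c).\]
So the support $T$ of $m$ is a critical triple system. Finally, by \eqref{eq:close} the triples through any point have total weight at least $s^6-2s^4$. Since $m\leq1$, there are at least three of them.
\end{proof}

\section{The complex}

\subsection{Construction}

From now on we fix a triple system as in Proposition \ref{prop:system}, together with its weight $m$. We define a finite triangle complex $K$ as follows. Start with six vertices $u_a$, $v_b$, where $a,b\in\Z/3$. Join $u_a$ to $v_b$ by one edge for each point of $P_{a+b}$. Every triple $\tau$ selects one edge from $u_a$ to $v_b$, namely the edge $\tau_{a+b}$. These nine edges form a complete bipartite graph $K_{3,3}$. Attach a cone over this graph with a new vertex $w_\tau$, for each $\tau\in T$.

Each triangle of $K$ has one vertex of each of the types $u,v,w$. We call its sides at $w$ the \emph{legs} and the third side the \emph{hypotenuse}. The link of $w_\tau$ is $K_{3,3}$. The links of $u_a$ and $v_b$ are copies of the incidence graph $L$, with hypotenuses corresponding to points and legs to triples. We set $G=\pi_1(K)$ and denote the universal covering by $\tilde K$.

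\begin{lemma}\label{lem:hyp}
The group $G$ is torsion-free and hyperbolic, and none of its finite index subgroups is free. The complex $\tilde K$ is simplicial.
\end{lemma}

\begin{proof}
Realize each triangle as the hyperbolic triangle with angles $\pi/5,\pi/5,\pi/2$ at $u,v,w$. Then every cycle in a link has length at least $2\pi$. Hence $\tilde K$ is CAT($-1$), see \cite{BH}, Chapter II.5. It follows that $K$ is aspherical and that $G$ is torsion-free and hyperbolic. Since the cells of $\tilde K$ are convex, $\tilde K$ is simplicial.

Every point lies in at least three triples, so $|T|\geq|P|$. Thus the Euler characteristic of $K$ is $6-3|P|+4|T|>1$. The same inequality holds for all finite coverings of $K$. None of them can be homotopy equivalent to a graph.
\end{proof}

\subsection{Harmonic maps}

The following argument is the non-linear version of Garland's method from \cite{W} and \cite{IN}, applied in a case of equality.

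\begin{proposition}\label{prop:flat}
Let $G'$ be a finite index subgroup of $G$. Assume that a group $\Gamma\supset G'$ acts convex cocompactly on a Hadamard manifold $X$. Then $X$ contains a non-degenerate, totally geodesic flat triangle.
\end{proposition}

\begin{proof}
Give each triangle of $K'=\tilde K/G'$ the weight $m(\tau)$ of the corresponding triple. For a $G'$-equivariant map $f$ from the vertices of $\tilde K$ to $X$, let $\mathsf U$, $\mathsf V$ and $\mathsf H$ be the weighted sums, over all triangles $uvw$ of $K'$, of
\[d(fu,fw)^2,\qquad d(fv,fw)^2\qquad\text{and}\qquad d(fu,fv)^2.\]

The energy $\mathsf U+\mathsf V$ attains its minimum. To see this, take a minimizing sequence $f_i$. After a nearest point projection, it has values in a convex set on which $\Gamma$ acts cocompactly. The images of all edges have uniformly bounded length. Choose $\gamma_i\in\Gamma$ such that $\gamma_if_i$ sends a fixed vertex into a fixed compact set. For each generator $g$ of $G'$, the elements $\gamma_ig\gamma_i^{-1}$ lie in a finite set. Passing to a subsequence, we may assume that they do not depend on $i$. Then the maps $\gamma_1^{-1}\gamma_if_i$ are $G'$-equivariant and subconverge to a minimizer $f$.

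Consider a vertex $w$. Let $A_a,B_b\in T_{fw}X$ be the logarithms of the images of its six neighbors. By the first variation formula, $\sum_aA_a+\sum_bB_b=0$. Hence
\[\sum_{a,b}|A_a-B_b|^2=\sum_{a,b}\big(|A_a|^2+|B_b|^2\big)+2\Big|\sum_aA_a\Big|^2.\]
Using \eqref{eq:log} and summing over all vertices of type $w$ in $K'$, we get
\begin{equation}\label{eq:w}
\mathsf H\geq\mathsf U+\mathsf V.
\end{equation}

Now consider a vertex $u$. The logarithms of the images of its neighbors define functions $y:T\to T_{fu}X$ and $z:P\to T_{fu}X$. This time the first variation gives $\sum m(\tau)y(\tau)=0$. Let $c$ be the weighted mean of $\bar z$. Then $c$ is the minimizing constant in \eqref{eq:crit} and $\mathcal M_m(z)=\mathcal M_m(z-c)+\mathcal M_m(c)$. Since $\bar z-y$ has mean $c$ as well,
\begin{align*}
\sum_\tau m(\tau)\sum_{p\in\tau}|z(p)-y(\tau)|^2
&=\mathcal D_m(z)+3\sum_\tau m(\tau)|\bar z(\tau)-y(\tau)|^2\\
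&\geq\tfrac12\mathcal M_m(z-c)+\mathcal M_m(c)\ \geq\ \tfrac12\mathcal M_m(z).
\end{align*}
Using \eqref{eq:log} and summing over all vertices of type $u$, we get $\mathsf V\geq\frac12\mathsf H$. In the same way the vertices of type $v$ give $\mathsf U\geq\frac12\mathsf H$.

Thus \eqref{eq:w} is an equality. It follows that equality holds in \eqref{eq:log} at the vertex $w$ of every triangle. So either we find the required flat triangle, or the three vertices of every triangle are mapped into a geodesic.

Assume the latter. Extend $f$ to the edges by geodesics. Then extend it equivariantly to $\tilde K$, mapping each triangle into the image of its boundary, which is a segment. The group $G'$ is torsion-free and therefore acts freely on $X$. We obtain a map $K'\to X/G'$ which induces an isomorphism of fundamental groups. Its image is a finite union of compact geodesic segments. This is a finite graph, because the intersection of two sufficiently short segments is connected. Hence $G'$ embeds in a free group, contradicting Lemma \ref{lem:hyp}.
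\end{proof}

\section{Thickening}

\subsection{The developing map}

Let $Y$ be the symmetric space of $\mathrm{SO}(2,n)$, with $\p=\C^n$ as in Section 2.2. Let $\omega=e^{2\pi i/3}$ and set $z_\tau=\frac13(\tau_0+\omega\tau_1+\omega^2\tau_2)$. For each $j$ we have
\begin{equation}\label{eq:z}
\omega^{-j}z_\tau=\tfrac12(x+iy),\qquad\text{where }x=\tau_j,\quad y=\tfrac1{\sqrt3}(\tau_{j+1}-\tau_{j+2}).
\end{equation}
Since $\tau$ consists of three unit vectors with sum zero, $x$ and $y$ are orthonormal. Note that $z_\tau$ determines $\tau$. We assign vectors in $\p$ to the oriented edges of $K$ by
\[
\xi(w_\tau,u_a)=\omega^az_\tau,\qquad
\xi(w_\tau,v_b)=-\omega^{-b}\bar z_\tau,\qquad
\xi(v_b,u_a)=\omega^{b-a}p.
\]
The last formula refers to the hypotenuse given by $p\in P_{a+b}$, and the bar now denotes complex conjugation. Reversing an edge changes the sign.

\begin{lemma}\label{lem:vectors}
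The edge vectors of any triangle commute and are the sides of a right isosceles triangle with hypotenuse $1$. At every vertex of $\tilde K$, the edge vectors define a simplexwise linear embedding of the closed star into $\p$.
\end{lemma}

\begin{proof}
Use \eqref{eq:z} with $j=a+b$ and put $c=\omega^{b-a}$. The three vectors above become $\frac c2(x+iy)$, $-\frac c2(x-iy)$ and $cx$. This proves the first statement.

At $w_\tau$ the edges form two tripods in the mutually orthogonal planes $\C z_\tau$ and $\C\bar z_\tau$. The star is a subset of the product of these tripods, and so it is embedded.

At $u_a$, the triangle spans the sector of all matrices $-c(\alpha x+i\beta y)$ with $\alpha\geq\beta\geq0$. Such a matrix has the singular values $\alpha$ and $\beta$. They distinguish the hypotenuse, where $\beta=0$, the leg, where $\alpha=\beta$, and the interior of the sector. An interior point determines both boundary rays, by uniqueness of the singular value decomposition. The ray of a hypotenuse determines $b$ and $p$, and the ray of a leg determines $\tau$. Hence the star is embedded. The same argument applies at $v_b$.
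\end{proof}

Let $\lambda>0$, and make each triangle of $\tilde K$ a Euclidean right isosceles triangle with hypotenuse $\lambda$. By Lemma \ref{lem:vectors}, the product of the elements $\exp(\lambda\xi)\in\mathrm{SO}(2,n)$ around any triangle is trivial. So there are elements $g_q\in\mathrm{SO}(2,n)$, one for each vertex $q$ of $\tilde K$, with $g_{q'}=g_q\exp(\lambda\xi(q,q'))$ along all edges. Embed the star of $q$ in $\p$ using the vectors $\lambda\xi$, and map it to $Y$ by $\zeta\mapsto g_q\exp(\zeta)o$. By commutativity, these maps fit together to a map
\[\Phi:\tilde K\to Y.\]
It is equivariant with respect to a homomorphism $G\to\mathrm{SO}(2,n)$, and it sends each triangle isometrically into a flat.

There is a constant $C\geq1$, independent of $\lambda$, with the following property. If $\sigma,\sigma'$ are intersecting closed simplices of $\tilde K$, and $k\in\sigma$, $k'\in\sigma'$, then
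\begin{equation}\label{eq:sep}
d(k,\sigma\cap\sigma')\leq C\,d(\Phi k,\Phi k').
\end{equation}
Indeed, both simplices lie in the star of a common vertex. For the linear embedding of this star into $\p$ such an estimate holds and is scale invariant. There are only finitely many types of stars, and the exponential map of $Y$ does not decrease distances.

\subsection{A neighborhood}

Fix a smooth function $\theta:\R\to[0,3]$ with $\theta=3$ on $(-\infty,0]$, $\theta'<0$ on $(0,1)$ and $\theta=0$ on $[1,\infty)$. Choose $c_0,C_0>0$ such that $|\theta'|,|\theta''|\leq C_0$ everywhere and $|\theta'|\geq c_0$ wherever $\frac13\leq\theta\leq2$. Let $\eta$ be given by Lemma \ref{lem:rank} for $\delta=c_0/(6C_0)$. Choose $\ell\geq1$ so large that $\epsilon=3C_0/\ell$ satisfies
\begin{equation}\label{eq:eps}
\epsilon<\min\Big\{\frac{c_0^2}8,\ c_0\sqrt\eta,\ \frac{c_0\eta}{12}\Big\}.
\end{equation}
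Finally, set
\[R_2=1,\quad R_1=(2C+1)(R_2+\ell),\quad R_0=(2C+1)(R_1+\ell),\quad R=R_0+\ell+1,\]
and fix $\lambda>8CR$. For a simplex $\sigma$ we write $R_\sigma=R_{\dim\sigma}$.

Let $U_\sigma\subset Y$ be the open $R$-neighborhood of $\Phi(\sigma)$. In the disjoint union of all $U_\sigma$, identify the two copies of $U_\sigma\cap U_{\sigma'}$ whenever $\sigma$ meets $\sigma'$. This relation is transitive. For if $\sigma'$ meets both $\sigma$ and $\sigma''$ and the three neighborhoods have a common point, then by \eqref{eq:sep} some point of $\sigma'$ is within $2CR$ of both faces $\sigma\cap\sigma'$ and $\sigma'\cap\sigma''$. Disjoint faces of $\sigma'$ have distance at least $\lambda/2>4CR$. So $\sigma$ meets $\sigma''$.

The quotient $\tilde U$ is a Hausdorff Riemannian manifold, locally isometric to $Y$. It contains $\tilde K$, and the sets $U_\sigma$ form a locally finite open cover. The group $G$ acts on $\tilde U$ isometrically and properly, hence freely.

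Let $f_\sigma:U_\sigma\to[0,R)$ be the distance to $\Phi(\sigma)$. For $t\in(0,1]$ define
\[\psi_t=\sum_\sigma\theta\Big(\frac{f_\sigma/t-R_\sigma}{\ell}\Big),\]
where each summand is extended by zero. These are continuous $G$-invariant functions. We also regard them as functions on $U=\tilde U/G$, where they have compact support. Call $\sigma$ \emph{active} at a point if $f_\sigma\leq t(R_\sigma+\ell)$ there. The other summands vanish near that point.

\begin{lemma}\label{lem:active}
Consider a point with $\psi_t<3$. The active simplices form a chain under inclusion, so there are at most three of them. For each of them, $f_\sigma>t$, and $f_\sigma$ agrees near the point with the distance to a complete totally geodesic submanifold. The gradients of these functions have pairwise non-negative scalar products.
\end{lemma}

\begin{proof}
Since $\psi_t<3$, we have $f_\rho>tR_\rho$ for every simplex $\rho$ for which $f_\rho$ is defined. Let $\sigma$ and $\sigma'$ be active. They intersect, by the construction of $\tilde U$. If $\rho=\sigma\cap\sigma'$ were a proper face of both, then \eqref{eq:sep} would give
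\[f_\rho\leq f_\sigma+C(f_\sigma+f_{\sigma'})\leq(2C+1)\,t\,(R_{\dim\rho+1}+\ell)=tR_\rho,\]
which is impossible. Similarly, if the nearest point of $\Phi(\sigma)$ were in a proper face $\Phi(\rho)$, then $f_\rho=f_\sigma\leq tR_\rho$. Hence $f_\sigma$ is locally the distance to the point, line or flat spanned by $\Phi(\sigma)$.

For $\sigma\subset\sigma'$, the given point and its nearest points on the two simplices form a triangle with a right angle on $\Phi(\sigma')$. Thus its angle at the given point is at most $\pi/2$.
\end{proof}

We define
\[W_t=\Big\{\psi_t\geq2-\frac1{2\ell}\Big\}\subset U,\qquad W=W_1.\]

\begin{lemma}\label{lem:top}
The set $W$ is a compact manifold with smooth connected boundary. The inclusion $K\to W$ is a homotopy equivalence, and $\pi_1(\partial W)\cong G$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:active}, near the level $2-1/(2\ell)$ the function $\psi_t$ is smooth, jointly with $t$, and satisfies $\nabla\psi_t\neq0$ and $\partial_t\psi_t>0$. We have $\psi_t\geq3$ on $K$. At any other point, $\psi_t$ is non-decreasing in $t$ and vanishes for small $t$. So every point of $W\setminus K$ lies on exactly one hypersurface $\partial W_t$, and $t:W\setminus K\to(0,1]$ is a proper submersion. Thus $W\setminus K\cong\partial W\times(0,1]$.

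It follows that $W$ deformation retracts onto each $W_t$. These sets form a neighborhood basis of the finite complex $K$. For small $t$ there is a retraction $W_t\to K$ which is homotopic to the inclusion within $W$. Hence $K\to W$ is a homotopy equivalence. Since $K$ has codimension at least $3$, the complement $W\setminus K$ is connected and has the same fundamental group as $W$.
\end{proof}

\subsection{The conformal change}

\begin{proposition}\label{prop:thick}
The manifold $W$ carries a metric with $\sec\leq0$ such that $\partial W$ is strictly convex and $\sec<0$ along $\partial W$.
\end{proposition}

\begin{proof}
Let $g$ be the locally symmetric metric and set $\varphi=\ell(2-\psi_1)$. Then $W=\{\varphi\leq\frac12\}$. On the set $\{0\leq\varphi\leq\frac12\}$ we have $1\leq\psi_1\leq2$. By Lemma \ref{lem:active}, the function $\varphi$ is smooth near this set, and
\[
\nabla\varphi=\sum_\sigma a_\sigma\nabla f_\sigma,\qquad
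\Hess\varphi\geq\sum_\sigma a_\sigma\Hess f_\sigma-\epsilon g\geq-\epsilon g.
\]
Here the sums run over the active simplices, and the coefficients $a_\sigma\in[0,C_0]$ are the corresponding values of $-\theta'$. One of the summands of $\psi_1$ lies between $\frac13$ and $2$, so one coefficient is at least $c_0$. Since the gradients have non-negative scalar products, $|\nabla\varphi|\geq c_0$.

Let $\chi(r)=0$ for $r\leq0$ and $\chi'(r)=e^{-1/r}$ for $r>0$. On $(0,\frac12]$ we have $\chi''\geq4\chi'\geq\chi'^2$. The metric $\bar g=e^{2\chi(\varphi)}g$ is smooth, and it has the curvature of $g$ where $\varphi\leq0$. At a point with $\varphi>0$, formula \eqref{eq:conf} reads
\begin{equation}\label{eq:new}
e^{2\chi}\,\overline{\sec}(\Pi)=\sec(\Pi)-\chi'\tr_\Pi\Hess\varphi-\chi''|(\nabla\varphi)^\top|^2-\chi'^2|(\nabla\varphi)^\perp|^2.
\end{equation}
We show that this is negative, using \eqref{eq:eps} in each of three cases.

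If $\sec(\Pi)\leq-\eta$, then \eqref{eq:new} is at most
\[-\eta+2\epsilon\chi'-c_0^2\chi'^2\leq-\eta+\epsilon^2/c_0^2<0.\]

If $|(\nabla\varphi)^\top|\geq c_0/2$, then \eqref{eq:new} is at most $(2\epsilon-c_0^2)\chi'<0$.

In the remaining case, $\sec(\Pi)>-\eta$ and $|(\nabla\varphi)^\perp|\geq c_0/2$. Some active simplex satisfies $a_\sigma|(\nabla f_\sigma)^\perp|\geq c_0/6$. Therefore $a_\sigma\geq c_0/6$ and $|(\nabla f_\sigma)^\perp|\geq\delta$. Lemma \ref{lem:rank} gives $\tr_\Pi\Hess f_\sigma\geq\eta$. Hence $\tr_\Pi\Hess\varphi\geq c_0\eta/6-2\epsilon>0$, and \eqref{eq:new} is again negative.

Finally, the second fundamental form of $\partial W$ with respect to $\bar g$ is a positive multiple of the restriction of
\[\Hess\varphi+\chi'(\tfrac12)\,|\nabla\varphi|^2g\ \geq\ (e^{-2}c_0^2-\epsilon)\,g.\]
This is positive by \eqref{eq:eps}, since $e^2<8$.
\end{proof}

\subsection{Proof of the main theorem}

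\begin{proof}[Proof of Theorem \ref{thm:main}]
The group $G=\pi_1(K)$ is torsion-free and hyperbolic by Lemma \ref{lem:hyp}. The second statement of the theorem is Proposition \ref{prop:flat}.

By Proposition \ref{prop:thick} and Lemma \ref{lem:collar}, the manifold $\hat W=W\cup([0,\infty)\times\partial W)$ has a complete metric of non-positive curvature in which $\partial W$ is convex. By Lemma \ref{lem:top}, its fundamental group is $G$. The universal covering of $\hat W$ is a Hadamard manifold. The preimage $\tilde W$ of $W$ in it is closed, connected and locally convex, hence convex. As $\tilde W/G=W$ is compact, the action of $G$ is convex cocompact.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
The end of $\hat W$ has the metric $dr^2+e^{2r}h$. Its cross-section $\partial W$ bounds $W$ and has the fundamental group $G$, by Lemma \ref{lem:top}. The Whitehead group of a torsion-free hyperbolic group vanishes, \cite{BLR}. So we can cut off the end of $\hat W$ at a large value of $r$ and glue in a manifold provided by Theorem \ref{thm:ontaneda}. We obtain a closed connected manifold $M\supset W$ with $\sec\leq0$ everywhere and $\sec<0$ outside $W$.

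Since $W$ is locally convex, each component of its preimage in the universal covering $\tilde M$ is a convex copy of $\tilde W$. A flat plane in $\tilde M$ would have to lie in one of these copies. But $\tilde W$ is quasi-isometric to $G$ and contains no flat plane. By the flat plane theorem, $\pi_1(M)$ is hyperbolic.

Moreover, $G=\pi_1(W)$ embeds in $\pi_1(M)$. Hence every finite index subgroup of $\pi_1(M)$ contains a finite index subgroup of $G$. By Theorem \ref{thm:main}, it does not embed in the fundamental group of a closed negatively curved manifold.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABB} Stephanie Alexander, David Berg and Richard Bishop.
\textit{Geometric curvature bounds in Riemannian manifolds with boundary.}
Trans. Amer. Math. Soc., 339:703--716, 1993.

\bibitem{BLR} Arthur Bartels, Wolfgang L\"uck and Holger Reich.
\textit{The K-theoretic Farrell--Jones conjecture for hyperbolic groups.}
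Invent. Math., 172:29--70, 2008.

\bibitem{Be} Igor Belegradek.
\textit{An assortment of negatively curved ends.}
J. Topol. Anal., 5, 2013.

\bibitem{BC} Noel Brady and John Crisp.
\textit{CAT(0) and CAT($-1$) dimensions of torsion free hyperbolic groups.}
Comment. Math. Helv., 82:61--85, 2007.

\bibitem{BH} Martin Bridson and Andr\'e Haefliger.
\textit{Metric spaces of non-positive curvature.}
Springer, 1999.

\bibitem{Ga} Howard Garland.
\textit{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups.}
Ann. of Math., 97:375--423, 1973.

\bibitem{GR} Chris Godsil and Gordon Royle.
\textit{Algebraic graph theory.}
Springer, 2001.

\bibitem{Gr} Mikhail Gromov.
\textit{Asymptotic invariants of infinite groups.}
London Math. Soc. Lecture Note Ser. 182, Cambridge University Press, 1993.

\bibitem{HW} David Haussler and Emo Welzl.
\textit{$\epsilon$-nets and simplex range queries.}
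Discrete Comput. Geom., 2:127--151, 1987.

\bibitem{IN} Hiroyasu Izeki and Shin Nayatani.
\textit{Combinatorial harmonic maps and discrete-group actions on Hadamard spaces.}
Geom. Dedicata, 114:147--188, 2005.

\bibitem{LS} Alexander Lytchak and Stephan Stadler.
\textit{Curvature bounds of subsets in dimension two.}
J. Differential Geom., 127, 2024.

\bibitem{O} Pedro Ontaneda.
\textit{Riemannian hyperbolization.}
Publ. Math. Inst. Hautes \'Etudes Sci., 131:1--72, 2020.

\bibitem{OA} OpenAI.
\textit{A hyperbolic group with no geometric CAT(0) action.}
Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{PV} Stefano Pigola and Giona Veronelli.
\textit{The smooth Riemannian extension problem.}
Ann. Sc. Norm. Super. Pisa Cl. Sci., 20, 2020.

\bibitem{T} Joel Tropp.
\textit{User-friendly tail bounds for sums of random matrices.}
Found. Comput. Math., 12:389--434, 2012.

\bibitem{W} Mu-Tao Wang.
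\textit{A fixed point theorem of discrete group actions on Riemannian manifolds.}
J. Differential Geom., 50:249--267, 1998.

\bibitem{Z} Andrzej \.Zuk.
\textit{La propri\'et\'e (T) de Kazhdan pour les groupes agissant sur les poly\`edres.}
C. R. Acad. Sci. Paris S\'er. I Math., 323:453--458, 1996.

\end{thebibliography}
\end{document}
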